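# Sunflowers with more than logarithmically many petals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every family of more than $((1+\varepsilon)k+C_\varepsilon\log s)^s$ sets of size at most $s$ contains a sunflower with $k$ petals. This replaces the product in the bound $(Ck\log s)^s$ of Bell, Chueluecha and Warnke by a sum. It gives the conjectured bound $(Ck)^s$ for all $k\ge\log s$, and it shows that the extremal size is $((1+o(1))k)^s$ whenever $k/\log s\to\infty$.

## 1. Introduction

A *$k$-sunflower* is a family of $k$ distinct sets whose pairwise intersections are all equal. Let $\mathrm{Sun}(k,s)$ be the largest size of a family of sets, each of size at most $s$, with no $k$-sunflower. Logarithms are natural.

### Previous results

Erdős and Rado [4] proved
$$(k-1)^s\le \mathrm{Sun}(k,s)\le (k-1)^s s!$$
and conjectured that $\mathrm{Sun}(k,s)\le c_k^s$. A common stronger form of the conjecture is $\mathrm{Sun}(k,s)\le (Ck)^s$.

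Fukuyama [7] improved the upper bound to $(Ck/\log\min(k,s))^s s!$, which saves a factor $(c_\varepsilon\log s)^s$ when $k\ge s^\varepsilon$. The breakthrough of Alweiss, Lovett, Wu and Zhang [1] was refined by Frankston, Kahn, Narayanan and Park [6] and by Rao [12]. It led to the bound of Bell, Chueluecha and Warnke [2],
$$\mathrm{Sun}(k,s)\le (Ck\log s)^s. \tag{1}$$
This is the best published general bound; see [9] for a recent account.

Two further results concern the extreme ranges of $k$. A preprint of Fukuyama [8] states the bound $(Ck^2\log s/\log\log s)^s$. Kostochka, Rödl and Talysheva [10] proved $\mathrm{Sun}(k,s)\le k^s(1+c_sk^{-2^{-s}})$, which is asymptotically exact when $s$ is fixed and $k\to\infty$.

### New results

**Theorem 1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $k,s\ge2$,*
$$\mathrm{Sun}(k,s)\le\big((1+\varepsilon)k+C_\varepsilon\log s\big)^s .$$

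The theorem has the following consequences.

* The base in (1) improves by a factor of order $\min(k,\log s)$.
* The strong form $\mathrm{Sun}(k,s)\le(Ck)^s$ of the conjecture holds for all $k\ge\log s$.
* $\mathrm{Sun}(k,s)^{1/s}=(1+o(1))k$ whenever $k/\log s\to\infty$. This includes the range $k\ge s^\varepsilon$ emphasized in [7].

The conjecture for fixed $k$ remains open, and there our base still has order $\log s$. Our bound is smaller than the one stated in [8] once $k\ge C\sqrt{\log\log s}$. We do not improve on [8] for smaller $k$.

Let $X$ be a finite set. A random set $A\subseteq X$ is *$q$-spread* if $\Pr(S\subseteq A)\le q^{|S|}$ for all $S\subseteq X$. A family is *$q$-spread* if some $q$-spread random set takes all its values in that family. Theorem 1 follows from a matching theorem.

**Theorem 2.** *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Let $k,s\ge2$ and $\kappa\ge(1+\varepsilon)k+C_\varepsilon\log s$. If $\mathcal F_1,\dots,\mathcal F_k$ are $(1/\kappa)$-spread families of sets of size at most $s$, then there are pairwise disjoint sets $A_1\in\mathcal F_1,\dots,A_k\in\mathcal F_k$.*

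Write $X_p$ for the random subset of $X$ containing each element independently with probability $p$. An *up-set* is an upward closed subset of a partially ordered set. We prove Theorem 2 greedily, using the next result.

**Theorem 3.** *For every $\varepsilon\in(0,1/2)$ there is $c\in(0,1/4]$ with the following property. Let $0<\eta<1$. Let $A$ be a $q$-spread random member of a family $\mathcal F\subseteq2^X$ of sets of size at most $s$, where $q\log(2s/\eta)\le c$.*

*(a) Let $0\le\delta\le1-\varepsilon$, and let $X_\delta$ be independent of $A$. For every up-set $\mathcal U\subseteq2^X$,*
$$\Pr(X_\delta\setminus A\in\mathcal U)\ \ge\ \Pr\big(X_{\delta(1-(1+\varepsilon)q)}\in\mathcal U\big)-\eta .$$

*(b) Let $\varepsilon\le\delta\le1$. With probability at least $1-\eta$, the family $\{F\in\mathcal F:F\subseteq X_\delta\}$ is $\big((1+\varepsilon)q/\delta\big)$-spread.*

The proof of (1) spends a random set of density about $q\log s$ on each petal. Part (a) says that a petal costs only $(1+\varepsilon)q$, once a random reserve has been set aside. One reserve serves all the petals. A statement of this kind, with a smaller reserve, is conjectured in [15, Conjecture 4.1].

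### Method

As in [1], we cover $A$ by random sets in successive rounds. In each round we couple $A$ with a sparse random set $W$ (Section 2). The coupling comes from the kernel method of Li [11]; see also [14].

The main new step is to reveal only the union $Z$ of $W$ with a much denser independent random set. A hypercontractive inequality (Section 3) shows that, conditionally on $Z$, the uncovered part of $A$ is *more* spread than $A$ was (Section 4). The costs of the rounds therefore form a convergent series (Section 5).

**Conventions.** All probability spaces are finite and may be enlarged. For $\mathbf q\in(0,\infty)^X$ put $\mathbf q^S=\prod_{x\in S}q_x$. We call $A$ *$\mathbf q$-spread* if $\Pr(S\subseteq A)\le\mathbf q^S$ for all $S$.

Apart from standard inequalities, we use only **Strassen's theorem** [13]. It says that if $U,V$ are random elements of a finite partially ordered set and $\Pr(U\in\mathcal U)\le\Pr(V\in\mathcal U)$ for every up-set $\mathcal U$, then $U$ and $V$ can be coupled so that $U\le V$.

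## 2. Coupling a spread set with independent variables

Fix $\Lambda=\{t_1,\dots,t_n\}$ with $0<t_1<\dots<t_n=\infty$. For $a>0$ let $\pi_a$ be the probability measure on $\Lambda$ with
$$\pi_a(\{t_1,\dots,t_j\})=\frac{at_j}{1+at_j}\qquad(j<n).$$

**Lemma 4.** *Let $A$ be $\mathbf q$-spread. Let $(E_x)_{x\in X}$ be independent variables with law $\pi_1$, independent of $A$. Then $(A,E)$ can be coupled with a vector $U$ of law $\bigotimes_{x}\pi_{q_x}$ so that $U_x\le E_x$ for all $x\in A$.*

For $n=2$ this says that a random thinning of a spread set is dominated by a product measure. A theorem of that form is derived from Li's method in [14]. We need many thresholds at once.

*Proof.* We first construct an operator in one coordinate. Fix $a$, and write $F_j=\pi_a(\{t_1,\dots,t_j\})$. For $f:\Lambda\to\mathbb R$, let $\bar f_j$ be the $\pi_a$-average of $f$ over $\{t_1,\dots,t_j\}$, and put
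$$V_j=\sum_{i\le j}\pi_a(t_i)\,(f(t_i)-\bar f_j)^2 .$$
Since $(F_{j+1}-F_j)(f(t_{j+1})-\bar f_{j+1})=F_j(\bar f_{j+1}-\bar f_j)$, we have
$$V_{j+1}-V_j=F_j(\bar f_j-\bar f_{j+1})^2+(F_{j+1}-F_j)(f(t_{j+1})-\bar f_{j+1})^2=\frac{(\bar f_j-\bar f_{j+1})^2}{1/F_j-1/F_{j+1}} .$$
Now $V_1=0$ and $1/F_j=1+1/(at_j)$, so
$$\operatorname{Var}_{\pi_a}f=a\sum_{j<n}\frac{(\bar f_j-\bar f_{j+1})^2}{1/t_j-1/t_{j+1}} . \tag{2}$$

Let $K_af$ be the unique function whose $\pi_1$-average over $\{t_1,\dots,t_j\}$ equals $\bar f_j$ for every $j$. The linear map $K_a$ has three properties.

1. $K_af(t_j)$ is a linear combination of $f(t_1),\dots,f(t_j)$.
2. $K_a1=1$ and $\mathbb E_{\pi_1}K_af=\mathbb E_{\pi_a}f$.
3. By (2), $\sqrt a\,K_a$ maps the mean-zero functions in $L^2(\pi_a)$ isometrically to mean-zero functions in $L^2(\pi_1)$.

Define $\tilde E_x=E_x$ for $x\in A$, and $\tilde E_x=\infty$ otherwise. Let $\mathcal U\subseteq\Lambda^X$ be a nonempty up-set, with indicator $f$ and with measure $\mu$ under $\bigotimes_x\pi_{q_x}$. By Strassen's theorem it suffices to prove $\Pr(\tilde E\in\mathcal U)\ge\mu$.

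Take the orthogonal decomposition $f=\sum_{S\subseteq X}f_S$ in $L^2(\bigotimes_x\pi_{q_x})$, where $f_S$ depends only on the coordinates in $S$ and has mean zero in each of them. Then $f_\emptyset=\mu$ and $\sum_S\|f_S\|_2^2=\mu$. For $T\subseteq X$, the sum $\sum_{S\subseteq T}f_S$ is the average of $f$ over the coordinates outside $T$. Define a function on $\Lambda^T$ by
$$g_T=\Big(\bigotimes_{x\in T}K_{q_x}\Big)\sum_{S\subseteq T}f_S .$$
By properties 2 and 3, under $\pi_1^{\otimes T}$ it has mean $\mu$ and second moment $\sum_{S\subseteq T}\|f_S\|_2^2/\mathbf q^S$. Hence $G=g_A((E_x)_{x\in A})$ satisfies
$$\mathbb EG=\mu,\qquad \mathbb EG^2=\sum_S\frac{\Pr(S\subseteq A)}{\mathbf q^S}\,\|f_S\|_2^2\le\mu .$$
The Cauchy–Schwarz inequality gives $\Pr(G\ne0)\ge\mu$.

If $G\neq0$, property 1 shows that some $z\in\mathcal U$ has $z_x\le E_x$ for all $x\in A$. Then $z\le\tilde E$, so $\tilde E\in\mathcal U$. ∎

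## 3. A hypercontractive inequality

The proof of the next lemma follows the classical Bonami–Beckner scheme of tensorizing a two-point inequality.

**Lemma 5.** *Let $0<p\le r<1$, $0<\tau\le1$ and $m\ge2$ satisfy $(mp/r)^\tau\le\min(\tau,r)/4$. Let $W\subseteq Z$ be random subsets of a finite set. Suppose that the pairs $(1_{x\in W},1_{x\in Z})$ are independent, with $\Pr(x\in W)=p$ and $\Pr(x\in Z)=r$. Then every function $h\ge0$ satisfies*
$$\big\|\mathbb E[h(W)\mid Z]\big\|_m\le\|h(W)\|_{1+\tau}.$$

*Proof.* Put $\beta=1+\tau$, $\rho=p/r$, $d=m\rho<1$ and $\psi(u)=(1+u)^\beta-1$.

Consider one coordinate first. By homogeneity and continuity we may assume $h(0)=1$ and $h(1)=1+u$ with $u\ge-1$. We must prove
$$N^\beta\le1+p\psi(u),\qquad\text{where } N=\big(1-r+r(1+\rho u)^m\big)^{1/m}.$$

*Case $u\le1/d$.* Here $|du|\le1$, so $(1+\rho u)^m\le e^{du}\le1+du+d^2u^2$. Thus $N^m\le1+mp(u+du^2)$. Since $\beta\le m$, concavity gives
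$$N^\beta\le1+\beta p(u+du^2).$$
On the other hand, Taylor's theorem gives a number $\zeta$ with $0<1+\zeta\le2/d$ such that
$$\psi(u)=\beta u+\tfrac12\beta\tau(1+\zeta)^{\tau-1}u^2\ge\beta u+\tfrac14\beta\tau d^{1-\tau}u^2\ge\beta(u+du^2).$$
The last step uses $d^\tau\le\tau/4$.

*Case $u>1/d$.* Here $N\le1+\rho u\le2du$. Using $d^\tau\le r/4$, we get
$$N^\beta-1\le\psi(\rho u)\le2\rho u(1+\rho u)^\tau\le4d^\tau\rho u^\beta\le pu^\beta\le p\psi(u).$$

The general case follows by induction on the number of coordinates. Suppose that the conditional expectation operators $T_1,T_2$ of two disjoint groups of coordinates satisfy the inequality. Then
$$\|T_1T_2h\|_m\le\big\|\,\|T_2h\|_{L^\beta(W_1)}\big\|_{L^m(Z_2)}\le\big\|\,\|T_2h\|_{L^m(Z_2)}\big\|_{L^\beta(W_1)}\le\|h\|_\beta .$$
The middle step is Minkowski's inequality, which applies because $m\ge\beta$. ∎

## 4. One round

In the next lemma, $Y$ is the part of the ground set not covered in earlier rounds.

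**Lemma 6.** *Let $0<\tau\le1/10$, $m\ge2$ and $L,\bar q>0$ satisfy*
$$m\bar qL\le(\tau/4)^{2/\tau}. \tag{3}$$
*Put*
$$p=\frac{\bar qL}{1+\bar qL},\qquad r=1-(1-p)(1-\tau),\qquad\gamma=(1+L)^{-(1-3\tau)}.$$
*Let $Y\subseteq X$. Let $A\subseteq X$ be $\mathbf q$-spread, with $|A|\le s$ and $q_x=\bar q$ for $x\in Y$.*

*Then $A$ can be coupled with $W\sim Y_p$ so that the following holds. Let $R\sim Y_\tau$ be independent of $(A,W)$, and let $Z=W\cup R\sim Y_r$. There is a set $A'\in\{A,\emptyset\}$, determined by $(A,Z)$, such that*
$$\Pr(A'\ne A)\le12se^{-m\tau},$$
*and, conditionally on $Z$, the set $A'$ is $\mathbf q'$-spread, where*
$$q'_x=e^{13\tau}q_x\cdot\begin{cases}1,&x\notin Y,\\ 1/r,&x\in Z,\\ \gamma,&x\in Y\setminus Z.\end{cases}$$

*Proof.* By (3) we have $p\le\tau$. Hence $\tau\le r\le2\tau$ and $1-r\ge e^{-3\tau}$. Also
$$mp/r\le(\tau/4)^{2/\tau}/\tau\le(\tau/4)^{1/\tau},$$
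so $p,r,\tau,m$ satisfy the hypothesis of Lemma 5.

**Step 1: the coupling.** Take $\Lambda=\{2^lL:l\in\mathbb Z,\ |l|\le M\}\cup\{\infty\}$ and write $\pi=\pi_1$. Choose $M$ so large that $2^{-M}L\le1$ and $\pi(\infty)^2\le\min_xq_x$. Let $E,U$ be as in Lemma 4, and set
$$W=\{x\in Y:U_x\le L\}\sim Y_p .$$
The conclusion depends only on the joint law of $(A,Z)$, so we may take $R$ independent of $(A,E,U)$.

Put $u_x(t)=\Pr(U_x\le t)/q_x$. Then $u_x(t)\le t$ and $u_x(\infty)=1/q_x$. For finite $t>1$ in $\Lambda$ we have $\pi(t)\le\Pr(E_x>t/2)\le2/t$. Summing two geometric series gives
$$\sum_{t\in\Lambda}\big(\pi(t)^2u_x(t)\big)^{1/3}\le\sum_{t\le1}t^{1/3}+\sum_{1<t<\infty}(4/t)^{1/3}+1\le5+8+1<e^3 .$$
By Hölder's inequality, every $\Lambda'\subseteq\Lambda$ therefore satisfies
$$\sum_{t\in\Lambda'}\pi(t)^{1-\tau}u_x(t)^\tau\le e^{9\tau}\pi(\Lambda')^{1-3\tau}. \tag{4}$$
The right side equals $e^{9\tau}$ for $\Lambda'=\Lambda$, and equals $e^{9\tau}\gamma$ for $\Lambda'=\{t\in\Lambda:t>L\}$.

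**Step 2: a moment bound.** Fix a nonempty $S\subseteq X$ and a subset $I\subseteq S\cap Y$. Put $O=(S\cap Y)\setminus I$ and
$$\mathcal E=\{S\subseteq A,\ Z\cap S=I\},\qquad \nu=\frac{\Pr(S\subseteq A)}{\mathbf q^S}\le1,\qquad B=e^{9\tau|S|}\gamma^{|O|}\mathbf q^S .$$
Let $h=\Pr(\mathcal E\mid W\setminus S)$ and $f=\Pr(\mathcal E\mid Z\setminus S)$. The set $R\setminus S$ is independent of $(1_{\mathcal E},W)$, so
$$f=\mathbb E[h\mid Z\setminus S].$$

Write $h=\sum_{\mathbf t\in\Lambda^S}h_{\mathbf t}$, where
$$h_{\mathbf t}=\Pr\big(\mathcal E,\ E_x=t_x\text{ for all }x\in S\ \big|\ W\setminus S\big).$$
Since $E$ is independent of $A$,
$$\mathbb Eh_{\mathbf t}\le\nu\,\mathbf q^S\prod_{x\in S}\pi(t_x).$$
The event defining $h_{\mathbf t}$ forces $U_x\le t_x$ for all $x\in S$. These coordinates of $U$ are independent of $W\setminus S$, so
$$\|h_{\mathbf t}\|_\infty\le\mathbf q^S\prod_{x\in S}u_x(t_x).$$
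Interpolating between the two bounds gives
$$\|h_{\mathbf t}\|_{1+\tau}\le\|h_{\mathbf t}\|_{1/(1-\tau)}\le(\mathbb Eh_{\mathbf t})^{1-\tau}\|h_{\mathbf t}\|_\infty^\tau\le\nu^{1-\tau}\mathbf q^S\prod_{x\in S}\pi(t_x)^{1-\tau}u_x(t_x)^\tau .$$

On $\mathcal E$, each $x\in O$ lies in $A\cap Y$ but not in $W$, so $E_x\ge U_x>L$. Thus $h_{\mathbf t}=0$ unless $t_x>L$ for all $x\in O$. The triangle inequality and (4) now give $\|h\|_{1+\tau}\le\nu^{1-\tau}B$. Apply Lemma 5 on $Y\setminus S$. Since $m(1-\tau)\ge1$, we obtain
$$\mathbb Ef^m\le\nu B^m. \tag{5}$$

**Step 3: discarding heavy sets.** Given $Z$, call $S$ *heavy* if $\Pr(S\subseteq A\mid Z)>(\mathbf q')^S$. The empty set is never heavy. Let $A'=\emptyset$ if $A$ contains a heavy set, and let $A'=A$ otherwise. Then $A'$ is conditionally $\mathbf q'$-spread. It remains to bound $\Pr(A'\ne A)$.

The sets $Z\cap S$ and $Z\setminus S$ are independent. So on the event $Z\cap S=I$ we have
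$$\Pr(S\subseteq A\mid Z)=\frac{f}{r^{|I|}(1-r)^{|O|}} .$$
If $S$ is also heavy, then $1-r\ge e^{-3\tau}$ gives $f>e^{\tau|S|}B$. By (5),
$$\Pr(\mathcal E,\ S\text{ heavy})\le\mathbb E\big[f\,1_{f>e^{\tau|S|}B}\big]\le\nu Be^{-(m-1)\tau|S|}\le\Pr(S\subseteq A)\,e^{(10-m)\tau|S|}.$$
There are at most $2^{|S|}$ choices of $I$, and $2e^{10\tau}<6$. Therefore
$$\Pr(A'\ne A)\le\sum_{S\ne\emptyset}\Pr(S\subseteq A)\,(6e^{-m\tau})^{|S|}\le(1+6e^{-m\tau})^s-1 .$$
If $6se^{-m\tau}\le1$, this is at most $12se^{-m\tau}$. Otherwise the claimed bound is trivial. ∎

## 5. Proof of Theorem 3

Both parts use the same iteration of Lemma 6, with different choices of two constants $\alpha\in(0,1/10]$ and $b\in(0,1/e]$.

### Parameters

For $j\ge0$ put
$$b_j=b^{(1+\alpha)^j},\qquad a_j=\frac{b_j}b,\qquad L_j=b_j^{-\alpha(1+\alpha)}-1,$$
$$\tau_j=\frac{\alpha^2}{14(j+1)^2},\qquad m_j=\frac1{\tau_j}\log\frac{48\cdot2^js}{\eta}.$$
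Round $j$ uses Lemma 6 with $(\tau,m,L,\bar q)=(\tau_j,m_j,L_j,qa_j)$. Let $p_j,r_j,\gamma_j$ be the corresponding values of $p,r,\gamma$.

We first check (3). We have $m_j\le(j+6)\tau_j^{-1}\log(2s/\eta)$, so (3) holds for every $j$ provided that
$$q\log(2s/\eta)\cdot\sup_{j\ge0}\ a_jL_j\,\frac{j+6}{\tau_j}\Big(\frac4{\tau_j}\Big)^{2/\tau_j}\le1 .$$
The supremum is finite, because $a_jL_j\le b_j^{1/2}/b$ decays doubly exponentially while the other factors are $\exp(O_\alpha((j+1)^3))$. Thus (3) holds in every round once $c$ is small in terms of $\alpha$ and $b$.

Next put $\lambda_j=\log(1/b_j)\ge1$. Since $13\tau_j+3\tau_j\alpha(1+\alpha)\lambda_j\le14\tau_j\lambda_j\le\alpha^2\lambda_j$, we have
$$e^{13\tau_j}\gamma_j\le e^{-\alpha\lambda_j}=a_{j+1}/a_j. \tag{6}$$
Finally, $\sum_j\tau_j\le\alpha^2/7$ and $r_j\le2\tau_j$, so
$$\sum_jr_j\le13\sum_j\tau_j\le\alpha. \tag{7}$$

### The iteration

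We construct disjoint random sets $Z_0,Z_1,\dots$ and sets $A^{(j)}\in\{A,\emptyset\}$, starting from $A^{(0)}=A$. Write
$$H_j=(Z_0,\dots,Z_{j-1}),\qquad Y^{(j)}=X\setminus(Z_0\cup\dots\cup Z_{j-1}).$$
We maintain the following invariant: conditionally on $H_j$, the set $A^{(j)}$ is $\mathbf q^{(j)}$-spread, where
$$q^{(j)}_x=\begin{cases}qa_j,&x\in Y^{(j)},\\[2pt] \dfrac{qa_i}{r_i}\,e^{13(\tau_i+\dots+\tau_{j-1})},&x\in Z_i,\ i<j.\end{cases} \tag{8}$$
This holds for $j=0$.

In round $j$, for each value of $H_j$, apply Lemma 6 to the conditional law of $A^{(j)}$, with $Y=Y^{(j)}$. Draw $W_j$ from its conditional law given $(A^{(j)},H_j)$ in the resulting coupling. Then draw $R_j\sim X_{\tau_j}$ independently of everything constructed so far, and set
$$Z_j=W_j\cup(R_j\cap Y^{(j)}).$$
Let $A^{(j+1)}$ be the set $A'$ of the lemma. By (6) the invariant is preserved. By the choice of $m_j$,
$$\Pr(A^{(j+1)}\ne A^{(j)})\le2^{-j}\eta/4 .$$

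Stop after $J$ rounds, where $J$ is so large that $|X|qa_J\le\eta/2$. Put
$$Z=\bigcup_{j<J}Z_j,\qquad R=\bigcup_{j<J}R_j .$$
Let $A^*=A^{(J)}$ if $A^{(J)}\subseteq Z$, and let $A^*=\emptyset$ otherwise. By (8), $A^{(J)}$ meets $Y^{(J)}$ with probability at most $\eta/2$. Hence
$$A^*\cup R\subseteq Z,\qquad\Pr(A^*\ne A)\le\eta. \tag{9}$$

We record two distributional facts.

First, $A,R_0,\dots,R_{J-1}$ are independent. So $R\sim X_u$ is independent of $A$, where $1-u=\prod_{j<J}(1-\tau_j)$.

Second, let $\sigma_x=j$ if $x\in Z_j$, and let $\sigma_x=J$ if $x\notin Z$. Given $H_j$, the set $Z_j$ contains each element of $Y^{(j)}$ independently with the deterministic probability $r_j$. So the $\sigma_x$ are independent and identically distributed, and $\Pr(\sigma_x=j)\le r_j$ for $j<J$. In particular $Z\sim X_v$, where
$$1-v=(1-u)\prod_{j<J}(1-p_j). \tag{10}$$
By (7), $u\le v\le\alpha$.

### Proof of (a)

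Take $b=1/e$. The inequalities $e^y-1\le ye^y$ and $1-e^{-y}\ge ye^{-y}$ give
$$L_j\le\alpha(1+\alpha)\lambda_jb_j^{-2\alpha},\qquad b_j-b_{j+1}\ge\alpha\lambda_jb_j^{1+\alpha}.$$
Consequently
$$\sum_ja_jL_j\le e(1+\alpha)\sum_jb_j^{-3\alpha}(b_j-b_{j+1})\le e(1+\alpha)\int_0^{1/e}y^{-3\alpha}\,dy=\frac{(1+\alpha)e^{3\alpha}}{1-3\alpha}.$$
Choose $\alpha\le\min(\varepsilon,1/10)$ so that this is at most $1+\varepsilon$. Since $p_j\le qa_jL_j$,
$$\Pi:=\prod_{j<J}(1-p_j)\ge1-(1+\varepsilon)q .$$

We have $\delta\le1-\varepsilon\le1-u$. Let $V\sim X_{\delta/(1-u)}$ be independent of everything else. Then $V\setminus R\sim X_\delta$ is independent of $A$, and $V\setminus Z\sim X_{\delta\Pi}$ by (10). By (9), with probability at least $1-\eta$,
$$(V\setminus R)\setminus A\supseteq V\setminus Z .$$
Since $\mathcal U$ is an up-set, (a) follows.

### Proof of (b)

Choose $\alpha\le\min(\varepsilon,1/10)$ with $e^\alpha/(1-\alpha)^2\le1+\varepsilon$, and take $b=\alpha^{1/\alpha}$. Then $a_{j+1}/a_j=b_j^\alpha\le\alpha$, so $\sum_ja_j\le1/(1-\alpha)$. Run the iteration with $\alpha\eta$ in place of $\eta$. This only requires decreasing $c$ by a factor depending on $\alpha$.

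Put $w(j)=e^\alpha qa_j/r_j$ for $j<J$, and $w(J)=0$. By (7) and (8),
$$\Pr(S\subseteq A^*\mid H_J)\le\prod_{x\in S}w(\sigma_x),\qquad\mathbb Ew(\sigma_x)\le\frac{e^\alpha q}{1-\alpha}.$$

Since $v\le\delta$, we can form $V\sim X_\delta$ as the union of $Z$ and a binomial random set independent of everything else. The pairs $(\sigma_x,1_{x\in V})$ are independent, and $w(\sigma_x)=0$ when $x\notin V$. Therefore
$$\Pr(S\subseteq A^*\mid V)\le\prod_{x\in S}\mathbb E\big[w(\sigma_x)\,\big|\,1_{x\in V}\big]\le\Big(\frac{e^\alpha q}{(1-\alpha)\delta}\Big)^{|S|}.$$

By (9) and Markov's inequality, with probability at least $1-\eta$ the set $V$ satisfies $\Pr(A^*\ne A\mid V)\le\alpha$. Fix such a $V$, and condition also on $A^*=A$. Then $A$ is a random member of $\mathcal F$ contained in $V$. It contains any given nonempty $S$ with probability at most
$$\frac1{1-\alpha}\Big(\frac{e^\alpha q}{(1-\alpha)\delta}\Big)^{|S|}\le\Big(\frac{(1+\varepsilon)q}\delta\Big)^{|S|}.$$
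This proves (b). Taking the smaller of the two values of $c$ completes the proof of Theorem 3. ∎

## 6. Disjoint sets and sunflowers

### Proof of Theorem 2

Write $\varepsilon_0$ for the $\varepsilon$ in the statement, and put $q=1/\kappa$. Choose $\varepsilon\in(0,1/2)$ with
$$\frac{(1+\varepsilon)^2}{(1-\varepsilon)(1+\varepsilon_0)}\le1-2\varepsilon .$$
For $0\le i\le k$ define
$$\beta_i=1-\frac{i(1+\varepsilon)^2q}{1-\varepsilon},\qquad q_i=\frac{(1+\varepsilon)q}{(1-\varepsilon)\beta_i}.$$
Since $kq\le1/(1+\varepsilon_0)$, we have $\beta_i\ge2\varepsilon$. Hence $(1-\varepsilon)\beta_i\ge\varepsilon$ and $q\le q_i\le2q/\varepsilon$. Also
$$\beta_{i+1}=\beta_i\big(1-(1+\varepsilon)q_i\big). \tag{11}$$

Put $\eta=1/(2k^2)$. Since $k\le\kappa$,
$$q_i\log(2s/\eta)\le\frac2\varepsilon\cdot\frac{\log s+\log(4\kappa^2)}\kappa .$$
We have $\kappa\ge C_{\varepsilon_0}\log s$. So if $C_{\varepsilon_0}$ is large enough, the right side is at most the constant $c$ of Theorem 3. That theorem then applies with $q$ and with every $q_i$.

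We construct pairwise disjoint random sets $A_i\in\mathcal F_i\cup\{\emptyset\}$, one at a time. Write $B_i=A_1\cup\dots\cup A_i$. We maintain that, for every up-set $\mathcal U$ and every $\delta\le1-\varepsilon$,
$$\Pr(X_\delta\setminus B_i\in\mathcal U)\ge\Pr(X_{\delta\beta_i}\in\mathcal U)-i\eta, \tag{12}$$
where $X_\delta$ is independent of $B_i$. This is trivial for $i=0$.

Suppose that (12) holds for some $i<k$. Let $\mathcal G$ be the up-set of all $V\subseteq X$ for which $\{F\in\mathcal F_{i+1}:F\subseteq V\}$ is $q_i$-spread. Theorem 3(b) gives $\Pr(X_{(1-\varepsilon)\beta_i}\in\mathcal G)\ge1-\eta$. So (12) with $\delta=1-\varepsilon$ yields
$$\Pr(X\setminus B_i\in\mathcal G)\ge1-(i+1)\eta. \tag{13}$$

If $X\setminus B_i\in\mathcal G$, let $A_{i+1}$ be a $q_i$-spread random member of $\mathcal F_{i+1}$ disjoint from $B_i$. Otherwise put $A_{i+1}=\emptyset$ and say that the step *fails*. In both cases $A_{i+1}$ is $q_i$-spread conditionally on $A_1,\dots,A_i$.

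Apply Theorem 3(a), conditionally on $A_1,\dots,A_i$, to the up-set $\{V:V\setminus B_i\in\mathcal U\}$. Then average, and use (12) and (11):
$$\begin{aligned}\Pr(X_\delta\setminus B_{i+1}\in\mathcal U)&\ge\Pr\big(X_{\delta(1-(1+\varepsilon)q_i)}\setminus B_i\in\mathcal U\big)-\eta\\&\ge\Pr(X_{\delta\beta_{i+1}}\in\mathcal U)-(i+1)\eta .\end{aligned}$$
This is (12) for $i+1$.

By (13), the probability that some step fails is at most $k^2\eta=1/2$. When no step fails, $A_1,\dots,A_k$ are the required sets. ∎

### Proof of Theorem 1

We use the standard reduction to a spread link, as in [1, 2, 12]. Let $\kappa=(1+\varepsilon)k+C_\varepsilon\log s$, and let $\mathcal F$ be a finite family of more than $\kappa^s$ sets of size at most $s$. Adding new private elements to the sets changes no pairwise intersection. So we may assume that every set has size exactly $s$.

Let $d(T)$ be the number of members of $\mathcal F$ containing $T$, and choose $T$ to maximize $\kappa^{|T|}d(T)$. The maximum is at least $d(\emptyset)>\kappa^s$, so $|T|<s$. Maximality gives $d(T\cup S)\le\kappa^{-|S|}d(T)$ for every $S$ disjoint from $T$. Hence the uniform distribution on
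$$\{F\setminus T:\ T\subseteq F\in\mathcal F\}$$
is $(1/\kappa)$-spread.

By Theorem 2, this family has $k$ pairwise disjoint members. They are nonempty and therefore distinct. Adding $T$ back to each gives a $k$-sunflower in $\mathcal F$. ∎

## 7. Sharpness and an application

**Sharpness of Theorem 2.** The coefficient of $k$ is asymptotically optimal, as the family of singletons of a $(k-1)$-element set shows.

The term $\log s$ is optimal up to a factor $O(\log\log s)$, by a standard example. Take $m^m$ disjoint blocks of size $m$. The family of blocks and the family of their transversals are both $(1/m)$-spread, and their members have size at most $s=m^m$. Every block meets every transversal, and $m\sim\log s/\log\log s$.

**Subsets of an $n$-element set.** Bucić, He and Lee [3] proved the Erdős–Szemerédi conjecture [5]: a family in $2^{[n]}$ with no $k$-sunflower has at most $3(2-1/(16k^3))^n$ members. The saving in the exponent has order $n/k^3$. Theorem 1 and the usual averaging argument give a larger saving when $k/(\log n)^{1/3}\to\infty$.

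**Corollary 7.** *There is an absolute constant $c>0$ such that, for $k,n\ge2$, every $\mathcal F\subseteq2^{[n]}$ with no $k$-sunflower satisfies*
$$|\mathcal F|\le4\cdot2^{\,n-cn/(k+\log n)} .$$

*Proof.* Put $\kappa=2k+C_1\log n$ and $t=\lfloor n/(8\kappa)\rfloor$. Let $n/4\le j\le3n/4$, and let $N_j$ be the number of members of $\mathcal F$ of size $j$. By Theorem 1, or trivially if $t\le1$, each $(j-t)$-set lies in at most $\kappa^t$ of these members. Thus $N_j\binom jt\le\binom n{j-t}\kappa^t$, which gives
$$N_j\Big/\binom nj\le\kappa^t\Big/\binom{n-j+t}t\le2^{-t}.$$
By Hoeffding's inequality, the remaining layers contain at most $2e^{-n/8}2^n$ sets. Therefore $|\mathcal F|\le(2^{-t}+2e^{-n/8})2^n\le4\cdot2^{n-n/(8\kappa)}$. ∎

## References

1. R. Alweiss, S. Lovett, K. Wu and J. Zhang, *Improved bounds for the sunflower lemma*, Ann. of Math. 194 (2021), 795–815.
2. T. Bell, S. Chueluecha and L. Warnke, *Note on sunflowers*, Discrete Math. 344 (2021), 112367.
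3. M. Bucić, F. He and H. Lee, *Proof of the Erdős–Szemerédi sunflower conjecture*, arXiv:2610.26686.
4. P. Erdős and R. Rado, *Intersection theorems for systems of sets*, J. London Math. Soc. 35 (1960), 85–90.
5. P. Erdős and E. Szemerédi, *Combinatorial properties of systems of sets*, J. Combin. Theory Ser. A 24 (1978), 308–313.
6. K. Frankston, J. Kahn, B. Narayanan and J. Park, *Thresholds versus fractional expectation-thresholds*, Ann. of Math. 194 (2021), 475–495.
7. J. Fukuyama, *Asymptotic improvement of the sunflower bound*, arXiv:1408.3671.
8. J. Fukuyama, *Sunflower bound with a sub-logarithmic base*, arXiv:2510.19037.
9. G. Ge, J. Wang, Z. Xu and X. Zhao, *Bounded VC-dimension implies the Erdős–Rado sunflower conjecture*, arXiv:2609.18995.
10. A. Kostochka, V. Rödl and L. Talysheva, *On systems of small sets with no large Δ-subsystems*, Combin. Probab. Comput. 8 (1999), 265–268.
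11. C. Li, *On $p$-spread measures*, arXiv:2609.08967.
12. A. Rao, *Coding for sunflowers*, Discrete Analysis (2020), Paper No. 2.
13. V. Strassen, *The existence of probability measures with given marginals*, Ann. Math. Statist. 36 (1965), 423–439.
14. *A note on a result of Chen Li: the thinning problem via the kernel method*, arXiv:2609.18458.
15. *Fractional expectation thresholds and the "second" Kahn–Kalai conjecture*, arXiv:2609.20546.
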